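\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\title{A Bifurcation Theorem for\\ Stochastic Partial Differential Equations}
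\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a bifurcation theorem for semilinear parabolic equations with nonlinear multiplicative noise that vanishes at a steady state. We need no comparison principle and no smallness of the noise, and finitely many Brownian motions suffice. Under dissipativity, reachability and irreducibility assumptions, a nontrivial stationary measure exists if and only if the top Lyapunov exponent $\lambda$ of the steady state is positive. As $\lambda\downarrow0$, all moments of every such measure are of order $\lambda$. The rescaled logarithm of the amplitude converges to a reflected Brownian motion, whatever the number of critical modes. The proof combines a small ball estimate, which comes from analyticity in the noise, with Dirichlet quotients and a Lamperti-type analysis. The results apply to the Swift-Hohenberg equation and to reaction-diffusion systems in up to three space dimensions.
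\end{abstract}

\section{Introduction}

When a steady state of a parabolic equation loses stability, center manifold theory explains what takes its place~\cite{Henry}. The dynamics reduces to the critical modes, and the bifurcating solutions are read off from a normal form. One would like a theorem of similar scope for stochastic partial differential equations (SPDEs) whose noise vanishes at the steady state.

Kuehn and Neam\c tu~\cite{KN} constructed local random center manifolds for parabolic equations with nonlinear multiplicative rough noise. Their main examples are reaction-diffusion and Swift-Hohenberg equations, and they name bifurcation theory as a next goal. For later work on local invariant manifolds see~\cite{GVR,GV}. Such manifolds describe a solution until it leaves a random neighborhood of the steady state. Amplitude equations~\cite{BF} describe it for small noise and finite time. Neither decides whether a new stationary state appears when the top Lyapunov exponent $\lambda$ crosses zero.\medskip

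For stochastic ordinary differential equations, Baxendale~\cite{Bax1,Bax2} answered this question under hypoellipticity and controllability assumptions. Nonzero solutions are transient, null recurrent or positive recurrent according to the sign of $\lambda$, and stationary moments grow linearly in $\lambda$. For parabolic SPDEs, the results known to us rely on positivity. Khoshnevisan, Kim, Mueller and Shiu~\cite{KKMS} treat scalar reaction-diffusion equations with weak or strong noise. Blessing and Rosati~\cite{BR} cover the whole range $\lambda>0$ for nonnegative solutions of scalar equations, and F\"oldes and Stacy~\cite{FS} prove persistence for nonnegative solutions of systems. Removing order preservation is singled out as a main challenge in~\cite{BR}. For \emph{linear} equations without order preservation, Hairer and Rosati~\cite{HR} constructed a Lyapunov functional for the direction of the solution. They obtained a spectral gap under stronger assumptions on the noise and the dissipation, and list the nonlinear problem among their long-term goals.\medskip

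In this work we solve the nonlinear problem for a general class of equations and describe the transition quantitatively. A typical example is
\begin{equation}\label{SHintro}
\mathrm{d}u=\big(-(1+\partial_x^2)^2u+\alpha u-u^3\big)\dd t+\sigma g(u)\big(\mathrm{d}W^0+\cos x\dd W^1+\sin x\dd W^2\big)
\end{equation}
on the circle, with arbitrary $\sigma>0$ and, for instance, $g(u)=u$ or $g(u)=(u+\sin u)/2$. Writing $|u|$ for the $L^2$-norm, we prove the following.
\begin{itemize}
\item[1)] Nonzero solutions decay exponentially if $\lambda<0$. They tend to zero in probability, but not almost surely, if $\lambda=0$. They persist if $\lambda>0$, and exactly in this case there is a stationary measure other than $\delta_0$ (Theorem~\ref{thm:tri}).
\item[2)] Near the threshold, $\varepsilon\log|u_{t/\varepsilon^2}|$ converges to a reflected Brownian motion with drift $\lim\lambda/\varepsilon$ (Theorem~\ref{thm:nf}). This process plays the role of the normal form. It is the same for pitchfork, Turing and Hopf instabilities.
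\item[3)] As $\lambda\downarrow0$, every nontrivial stationary measure $\mu$ satisfies $\int|u|^p\dd\mu\asymp\lambda$ for each $p>0$. The law of $-\lambda\log|u|$ under $\mu$ converges to an exponential law (Theorem~\ref{thm:scal}).
\end{itemize}
Statements 2) and 3) make rigorous for SPDEs the picture known in physics as on-off intermittency~\cite{Pik,HPH}. Related Brownian limits for products of random matrices are proved in~\cite{CLR}.\medskip

There are two main difficulties. The first is that the direction $u/|u|$ does not stay in a compact set. It may move to high frequencies, where the solution decays arbitrarily fast and the linearization need not dominate. That noise can destabilize such states is the idea of~\cite{HR}. We prove a version for the nonlinear equation by combining the classical Dirichlet quotient method~\cite{BT,BN} with a small ball estimate.

The second difficulty is that the usual approach solves a Poisson equation for the direction process~\cite{BR}, which requires a good ergodic theory for that process. We use no ergodic property of the direction. The small ball estimate shows directly that the logarithm of the amplitude is additive up to bounded errors, as it is for products of positive matrices~\cite{FK}. This estimate is in the spirit of the Carbery-Wright inequality~\cite{CW}. Its proof combines Cartan's estimate with the F\"ollmer drift~\cite{Fo}, which Eldan and Lee~\cite{EL} used for a different anti-concentration problem. The last part of the argument adapts methods of Lamperti~\cite{Lam1,Lam2}.\medskip

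Our noise is Brownian, so the non-Markovian rough signals allowed in~\cite{KN} are not covered. We do not count the nontrivial ergodic measures, and our estimates hold for all of them. For fixed $\lambda>0$ we bound all moments of $\log|u|$, whereas~\cite{BR} obtains negative moments in the order-preserving case.\medskip

Section~\ref{sec:heur} explains the strategy and Section~\ref{sec:prelim} states the assumptions. The small ball estimate is proved in Section~\ref{sec:small}. We use it to control the frequency in Section~\ref{sec:freq} and the amplitude in Section~\ref{sec:add}. Section~\ref{sec:chain} studies an embedded Markov chain, from which the main theorems follow in Section~\ref{sec:main}. In Section~\ref{sec:ex} we verify the assumptions for concrete equations.

\section{Heuristic Overview}\label{sec:heur}

\subsection{The Scalar Pitchfork}

Consider $\mathrm{d}x=(\lambda x-x^3)\dd t+\sigma x\circ\mathrm{d}W$ with $x>0$, see~\cite[Chapter~9]{Arnold}. The logarithm $z=\log x$ solves
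\[
\mathrm{d}z=(\lambda-e^{2z})\dd t+\sigma\dd W .
\]
It is a Brownian motion with drift $\lambda$, and the nonlinearity acts as a wall near $z=0$. The invariant density $x^{2\lambda/\sigma^2-1}e^{-x^2/\sigma^2}$ is integrable exactly if $\lambda>0$. For small $\lambda$ the solution is typically exponentially small in $1/\lambda$. It is of order one during a fraction of time of order $\lambda$, and these bursts determine all moments. The deterministic amplitude $\sqrt\lambda$ is no longer typical.

\subsection{Goal and Strategy}

We want to show that $\log|u_t|$ behaves like $z_t$ for an SPDE. Let $\Phi_{s,t}$ be the solution operator of the linearized equation and fix a unit vector $e$. The number $\langle e,\Phi_{0,n+1}v\rangle$ can be factorized in two ways:
\begin{equation}\label{twoways}
|\Phi_{0,n}v|\,\Big\langle e,\Phi_{n,n+1}\frac{\Phi_{0,n}v}{|\Phi_{0,n}v|}\Big\rangle
=|\psi|\,\Big\langle\frac{\psi}{|\psi|},\Phi_{0,1}v\Big\rangle,\qquad\psi=\Phi_{1,n+1}^*e .
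\end{equation}
Each bracket contains a unit time step that is independent of the two vectors around it. Suppose that such brackets are rarely small. Since $\psi$ does not depend on $v$, it follows that $\log|\Phi_{0,n}v|$ does not depend on the unit vector $v$, up to an error that is bounded uniformly in $n$. Hence it behaves like a random walk.

The same is true for a nonlinear solution of size $e^{-\rho}$ over a time $\rho^{3/2}$. In this time the logarithm moves by about $\rho^{3/4}$, so the solution stays small. A bounded error over this time corresponds to a drift of size $\rho^{-3/2}$. This is below the order $1/\rho$ at which a drift affects recurrence.

\section{Preliminaries}\label{sec:prelim}

Let $H$ be a real separable Hilbert space with norm $|\cdot|$, and let $A\ge1$ be self-adjoint with compact resolvent. Fix $\theta\in(0,1]$ and put $V=D(A^{\theta/2})$, $\|u\|=|A^{\theta/2}u|$ and $V_*=V\setminus\{0\}$. The \emph{frequency} and the \emph{depth} of $u\in V_*$ are
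\[
N(u)=\|u\|^2/|u|^2\ge1,\qquad\rho(u)=-\log|u| .
\]
For independent Brownian motions $W^0,\dots,W^m$ we consider the It\^o equation and its linearization
\begin{align}
\mathrm{d}u&=(-Au+F(u))\dd t+\sum_{k=0}^mG_k(u)\dd W^k,\label{spde}\\
\mathrm{d}v&=(-A+L)v\dd t+\sum_{k=0}^mB_kv\dd W^k.\label{lin}
\end{align}
The coefficients $F,G_k,L,B_k$ may depend on a parameter $\alpha$ in a compact interval, which we usually suppress. We write $\Phi_{s,t}v$ for the solution of~\eqref{lin} with $\cF_s$-measurable value $v$ at time $s$. The \emph{adjoint equation} is~\eqref{lin} with $L^*,B_k^*$ in place of $L,B_k$. We write $\Psi_{s,t}\psi$ for its solution at time $t-s$, started at $\psi$ and driven by the reversed Brownian motion $W_t-W_{t-\cdot}$. No stochastic flow is needed.\medskip

\textbf{Notation:} Constants $c,C>0$ may change from line to line. They are uniform in $\alpha$ unless stated otherwise. For a random variable $Y$ we write $Y=\cO(a)$ if $\E|Y|^p\le C_pa^p$ for every $p<\infty$, while $O(a)$ denotes a deterministic bound. The maximum of $k$ variables that are uniformly $\cO(a)$ is $\cO(k^\delta a)$ for every $\delta>0$. The exponent $r\ge1$ may increase from line to line but never depends on $p$.

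\begin{assumptions}\label{ass}\
\begin{itemize}
\item[(\textbf{D})] \emph{Dissipativity.} The maps $F:V\to H$ and $G_k:V\to V$ vanish at $0$, and
\begin{equation}\label{growth}
\langle F(u),u\rangle\le C|u|^2,\qquad|G_k(u)|\le C|u|,\qquad\|G_k(u)\|\le C\|u\| .
\end{equation}
For $u_0\in V$, equation~\eqref{spde} has a pathwise unique solution with paths in $C([0,\infty);V)\cap L^2_{\rm loc}([0,\infty);D(A^{(1+\theta)/2}))$. It is a measurable function of $(u_0,W)$ and a strong Markov process. On bounded subsets of $V$, the map $u_0\mapsto u_t$ is continuous in probability with respect to $|\cdot|$. For all $p\ge2$, and with $0/0=0$,
\begin{equation}\label{diss}
\E\|u_t\|^p\le C_p\big(1+e^{-c_pt}\|u_0\|^p\big),\qquad\int_0^1\frac{|F(u_t)|^2}{|u_t|^2}\dd t=\cO\big((1+\|u_0\|)^r\big).
\end{equation}
\item[(\textbf{L})] \emph{Linearization.} The operators $L,B_k$ are bounded on $H$ and norm-continuous in $\alpha$. The operators $B_k,B_k^*$ are bounded on $V$, and $B_0=\sigma\,\mathrm{Id}$ with $\sigma\ne0$. For some $\gamma\in(0,1]$,
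\begin{equation}\label{linerr}
\E|u_1-\Phi_{0,1}u_0|\le C\|u_0\|^{1+\gamma}\qquad\text{if }\|u_0\|\le1 .
\end{equation}
\item[(\textbf{I})] \emph{Irreducibility in mean square.} There is $\beta\in(0,1)$ such that, for all $v,\psi\in V$ with $|v|=|\psi|=1$,
\begin{align}
\min\big\{\E|\Phi_{0,1}v|^2,\ \E|\Psi_{0,1}v|^2\big\}&\ge\exp\big(-CN(v)^{\beta/\theta}\big),\label{I1}\\
\E\langle\psi,\Phi_{0,1}v\rangle^2&\ge\exp\big(-C(N(v)+N(\psi))^r\big).\label{I2}
\end{align}
\item[(\textbf{R})] \emph{Reachability.} For all $R,\delta>0$ there are $t,c>0$ such that $\PP(|u_t|\le\delta)\ge c$ whenever $\|u_0\|\le R$.
\end{itemize}
\end{assumptions}

These assumptions are in force up to the end of Section~\ref{sec:main}. Under $e^{-tA}$, an eigenvector of frequency $N$ decays at rate $N^{1/\theta}$. Thus~\eqref{I1} only asks that the noise slows this decay down in mean square. Assumption (\textbf{R}) excludes attractors that are unrelated to the steady state. A stationary probability measure on $V$ is called \emph{nontrivial} if it gives no mass to $0$.

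The energy estimates for~\eqref{lin} in $H$ and in $V$ give
\begin{equation}\label{energy}
|\Phi_{0,1}v|=\cO(|v|),\qquad\E\|\Phi_{0,1}v\|^2\le C\int_0^1\E\|\Phi_{0,t}v\|^2\dd t\le C|v|^2 .
\end{equation}
With $S_t=e^{t(-A+L)}$, iteration of the mild formulation yields the Wiener chaos expansion
\begin{equation}\label{chaos}
\Phi_{0,t}v=\sum_{\nu\ge0}\ \sum_{k_1,\dots,k_\nu}\ \int_{0<t_1<\dots<t_\nu<t}S_{t-t_\nu}B_{k_\nu}S_{t_\nu-t_{\nu-1}}\cdots B_{k_1}S_{t_1}v\dd W^{k_1}_{t_1}\cdots\mathrm{d}W^{k_\nu}_{t_\nu}.
\end{equation}
Comparing kernels gives $\langle\psi,\Phi_{s,t}v\rangle=\langle\Psi_{s,t}\psi,v\rangle$ almost surely for deterministic $\psi$ and $v$. This extends by approximation to $\cF_s$-measurable $v$.

We use Cartan's lower bound for analytic functions~\cite[Lecture~11]{Levin} in the following form. The vector-valued case follows from the scalar one by projecting onto the value at a point where the maximum over $[0,1]$ is attained.

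\begin{lemma}\label{cartan}
Let $f$ be holomorphic near $\{|z|\le7\}$ with values in a Hilbert space. Suppose that $|f|\le K$ on this disc and $\max_{[0,1]}|f|\ge Ke^{-b}$, where $b>0$. Then, with absolute constants,
\[
\mathrm{Leb}\big\{z\in[0,1]:|f(z)|\le Ke^{-yb}\big\}\le Ce^{-cy}\qquad\text{for all }y\ge0 .
\]
\end{lemma}

\section{A Small Ball Estimate}\label{sec:small}

The lower bounds in (\textbf{I}) could be due to very rare events. The next result rules this out, at the price of a logarithm in the exponent.

\begin{proposition}\label{smallball}
Let $T$ be a linear contraction from $H$ into a Hilbert space, let $|v|=1$ and $M\ge2$. If $\E|T\Phi_{0,1}v|^2\ge e^{-M}$, then $\log|T\Phi_{0,1}v|=\cO(M\log M)$.
\end{proposition}

\begin{proof}
Put $Z=T\Phi_{0,1}v$ and work in the filtration of $W$ on $[0,1]$. By~\eqref{energy} the positive part of $\log|Z|$ is $\cO(1)$. It suffices to prove that
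\begin{equation}\label{tail}
\PP\big(\log|Z|\le-C(M+s)(\log M+s)\big)\le5e^{-s}\qquad\text{for }s\ge1 .
\end{equation}

\emph{Step 1: a drift that makes $Z$ large.} By~\eqref{energy} and the Paley-Zygmund inequality, the event $\Omega_0=\{|Z|\ge e^{-M}\}$ has probability at least $e^{-C_1M}$. Let $\QQ$ be the probability measure with density proportional to $\mathbf 1_{\Omega_0}+e^{-s}\PP(\Omega_0)$. It is equivalent to $\PP$, its density is at most $e^{C_1M}$, and $\QQ(\Omega_0^c)\le e^{-s}$. By martingale representation and Girsanov's theorem, there is a predictable $h$ such that $\widetilde W=W-\int_0^\cdot h\dd t$ is a $\QQ$-Brownian motion, and the logarithm of the density process is
\[
\int_0^th\cdot\mathrm{d}\widetilde W+\frac12\int_0^t|h|^2\dd t'\le C_1M .
\]
Let $R^2=4C_1M+32s$. Let $\bar h$ equal $h$ until $\int|h|^2$ exceeds $R^2$, and zero afterwards. If this happens before time one, the stochastic integral is at most $-R^2/4$ at that moment. By the exponential martingale inequality this has $\QQ$-probability at most $e^{-R^2/32}\le e^{-s}$.

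\emph{Step 2: complex multiples of the drift.} For $z\in\mathbb C$ let $v^z$ solve, in the complexification of $H$,
\[
\mathrm{d}v^z=(-A+L)v^z\dd t+\sum_kB_kv^z\big(\mathrm{d}\widetilde W^k+z\bar h^k\dd t\big),\qquad v^z_0=v .
\]
By It\^o's formula, $|v^z_t|^2\exp(-C\int_0^t(1+|z||\bar h|))$ is a $\QQ$-supermartingale. Hence $\E_\QQ|v_1^z|^2\le e^{C(1+|z|R)}$. The same estimate applies to the triangular linear systems satisfied by $v^z$ and its divided differences in $z$. It shows that $z\mapsto v^z_1$ is entire with values in $L^2(\QQ)$. Apply Cauchy's estimates on $|z|=14$ to its Taylor coefficients. Summing the series gives a random holomorphic function $f$ with $f(z)=Tv_1^z$ almost surely for each $z$, and
\[
\E_\QQ\sup_{|z|\le7}|f(z)|\le e^{CR}.
\]
On $\{\bar h=h\}$ we have $f(1)=Z$. So there is an event $\Omega_1$ with $\QQ(\Omega_1)\ge1-3e^{-s}$ on which $|f(1)|\ge e^{-M}$ and $\sup_{|z|\le7}|f|\le K:=e^{CR+s}$. On $\Omega_1$, Lemma~\ref{cartan} applies with $b=M+\log K\le C(M+s)$.

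\emph{Step 3: removing the drift.} Let $\delta=e^{-s}/R$. Choose $y\le C(\log M+s)$ such that the bound in Lemma~\ref{cartan} is at most $\delta e^{-s}$. By Fubini's theorem there is a deterministic $z\in[0,\delta]$ with
\[
\QQ\big(|f(z)|\le e^{-yb}\big)\le4e^{-s}.
\]
By Girsanov's theorem, $\widetilde W+z\int_0^\cdot\bar h\dd t$ is a Brownian motion under a measure $\QQ^z$ whose relative entropy with respect to $\QQ$ is at most $z^2R^2/2$. Under $\QQ^z$, the variable $f(z)$ has the law of $Z$ under $\PP$. By Pinsker's inequality, $\QQ^z$ and $\QQ$ differ by at most $zR\le e^{-s}$ on any event. This proves~\eqref{tail}.
\end{proof}

\section{Control of the Frequency}\label{sec:freq}

We first show that the frequency cannot grow quickly, and then that it cannot stay large. Put $K=\int_0^2|F(u_t)|^2|u_t|^{-2}\dd t$. By~\eqref{diss} and the Markov property,
\begin{equation}\label{Kbound}
K=\cO\big((1+\|u_0\|)^r\big).
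\end{equation}

\begin{lemma}\label{dirichlet}
If $u_0\in V_*$, then almost surely $u_t\ne0$ for all $t$. For $p\ge2$ and every stopping time $\tau\le2$,
\begin{equation}\label{Nprop}
\E\Big[\sup_{\tau\le t\le2}N(u_t)^p\,\Big|\,\cF_\tau\Big]\le C_p\big(N(u_\tau)^p+\E[K^p\mid\cF_\tau]\big).
\end{equation}
Moreover,
\begin{equation}\label{osc}
\sup_{t\le1}|\rho(u_t)-\rho(u_0)|=\cO\big((N(u_0)+\|u_0\|)^r\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi=u/|u|$ and let $\nu$ be the spectral measure of $A$ at $\pi$, so that $N=\int x^\theta\dd\nu$. Define
\[
\cD=|A^{(1+\theta)/2}\pi|^2-N|A^{1/2}\pi|^2=\int(x-N^{1/\theta})(x^\theta-N)\dd\nu(x).
\]
The integrand is at least $(x^\theta-N)^2$, and it is at least $x/2$ for $x\ge(2N)^{1/\theta}$. Together with Jensen's inequality this gives
\begin{equation}\label{spec}
|(A^\theta-N)\pi|^2\le\cD,\qquad N^{1/\theta}\le|A^{1/2}\pi|^2\le(2N)^{1/\theta}+2\cD .
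\end{equation}
As long as $u\ne0$, It\^o's formula for $|u|^2$ and $\|u\|^2$ (see~\cite{KR}) and~\eqref{growth} yield
\begin{align}
\mathrm{d}N&\le\big(-2\cD+2\langle F(u)/|u|,(A^\theta-N)\pi\rangle+CN\big)\dd t+\mathrm{d}M\notag\\
&\le\big(-\cD+|F(u)|^2/|u|^2+CN\big)\dd t+\mathrm{d}M,\label{dN}\\
\mathrm{d}\log|u|&=\big(-|A^{1/2}\pi|^2+\langle F(u),u\rangle/|u|^2+O(1)\big)\dd t+\mathrm{d}M'.\label{dlog}
\end{align}
Here $M,M'$ are local martingales with $\mathrm{d}\langle M\rangle\le CN^2\dd t$ and $\mathrm{d}\langle M'\rangle\le C\dd t$.

Stop when $|u|\le1/j$ or $N\ge j$. The Burkholder-Davis-Gundy and Gronwall inequalities, applied to~\eqref{dN}, give~\eqref{Nprop} and the same bound for $\int_\tau^2\cD\dd t$. Then~\eqref{spec}, \eqref{dlog} and~\eqref{Kbound} give~\eqref{osc}. These bounds are uniform in $j$. Hence $u$ does not reach zero, and we may let $j\to\infty$.
\end{proof}

\begin{proposition}\label{contract}
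There is $q\ge1$ such that, for all $p\ge2$ and $u_0\in V_*$,
\[
\E N(u_2)^p\le\tfrac12N(u_0)^p+C_p(1+\|u_0\|)^{qp}.
\]
\end{proposition}

\begin{proof}
Take $q=2r$ with $r$ from~\eqref{Kbound}, and write $N_0=N(u_0)$. If $N_0$ is at most a constant times $(1+\|u_0\|)^q$, the claim follows from~\eqref{Nprop}. So we may assume that $N_0$ is large, $\|u_0\|\le N_0$ and $K=\cO(N_0^{1/2})$. For $\eta\in(0,1)$ let $\tau=\inf\{t:N(u_t)\le\eta N_0\}$. By~\eqref{Nprop} and the Cauchy-Schwarz inequality,
\[
\E N(u_2)^p\le C_p\big(\eta^p+N_0^{-p/2}+\PP(\tau>2)^{1/2}\big)N_0^p .
\]
It remains to show, for fixed $\eta$, that $\PP(\tau>2)\to0$ uniformly as $N_0\to\infty$.

Put $\Lambda=(\eta N_0)^{1/\theta}$ and fix $\delta>0$ with $(1+\delta)\beta<1$. The following statements hold on $\{\tau>2\}$ outside an event of probability $o(1)$. By~\eqref{growth}, \eqref{spec} and~\eqref{dlog},
\[
|u_1|\le e^{-\Lambda/2}|u_0|,\qquad|u_2|\le e^{-\Lambda/2}|u_1| .
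\]
By~\eqref{Nprop} we have $N(u_1)\le N_0^{1+\delta}$, and hence $\|u_1\|\le e^{-\Lambda/3}$. By~\eqref{linerr} and Markov's inequality,
\[
|u_2-\Phi_{1,2}u_1|\le N_0\|u_1\|^{1+\gamma}\le e^{-\gamma\Lambda/4}|u_1| .
\]
With $\pi_1=u_1/|u_1|$ we conclude that $\log|\Phi_{1,2}\pi_1|\le-\gamma\Lambda/5$.

On the other hand, on $\{N(u_1)\le N_0^{1+\delta}\}$, Proposition~\ref{smallball} and~\eqref{I1} give
\[
\E\big[\,\big|\log|\Phi_{1,2}\pi_1|\big|\;\big|\;\cF_1\big]\le CN_0^{(1+\delta)\beta/\theta}\log N_0=o(\Lambda).
\]
By Markov's inequality, $\PP(\tau>2)=o(1)$.
\end{proof}

Define the weight $w(u)=N(u)+(1+\|u\|)^q$.

\begin{corollary}\label{weights}\
\begin{itemize}
\item[(a)] For $v\in V_*$, both $N(\Phi_{0,t}v)$ and $N(\Psi_{0,t}v)$ are $\cO(N(v))$, uniformly in $t\ge0$.
\item[(b)] For $p\ge2$ we have $\E w(u_t)^p\le C_p(1+e^{-c_pt}w(u_0)^p)$. Every nontrivial stationary measure satisfies $\int w^p\dd\mu\le C_p$.
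\item[(c)] There is $w_0$ such that $\Gamma=\{u\in V_*:w(u)\le w_0\}$ has the following property. For $s\in[0,1)$, the first time $\varsigma\in s+\mathbb N_0$ with $u_\varsigma\in\Gamma$ satisfies
\[
\varsigma+\sup_{t\le\varsigma}|\rho(u_t)-\rho(u_0)|=\cO(w(u_0)^r).
\]
\end{itemize}
\end{corollary}

\begin{proof}
The two preceding proofs use only~\eqref{growth}, \eqref{Kbound}, \eqref{linerr} and~\eqref{I1}. They therefore apply to~\eqref{lin} and to the adjoint equation, each being its own linearization. By homogeneity we may normalize $\|v\|=1$, so that $\E N(\Phi_{0,2}v)^p\le\frac12N(v)^p+C_p$, and likewise for $\Psi$. Iteration and~\eqref{Nprop} give (a). In the same way Proposition~\ref{contract} and~\eqref{diss} give the first claim in (b). The second follows by integrating $\min\{w^p,R\}$ and letting first $t$ and then $R$ tend to infinity.

By (b) there are an integer $j_0$ and a number $w_0$ such that $\E w(u_{j_0})^2\le\frac12w(u_0)^2$ for $u_0\notin\Gamma$. Hence $\PP(\varsigma>j)\le Ce^{-cj}w(u_0)^2$. By (b) and~\eqref{osc}, the oscillation of $\rho(u_t)$ on $[j,j+1]$ is $\cO(w(u_0)^r)$ uniformly in $j$. Multiplying by $\mathbf 1_{\{\varsigma>j\}}$, using H\"older's inequality and summing over $j$ proves (c).
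\end{proof}

The set $\Gamma$ is fixed from now on. Note that $\rho$ is bounded below on $\Gamma$.

\section{Almost Additivity of the Amplitude}\label{sec:add}

Fix a unit eigenvector $e$ of $A$. For integers $0\le j\le k$ put $X_{j,k}=\log|\Phi_{j,k}e|$. This variable depends only on the increments of $W$ in $[j,k]$.

\begin{proposition}\label{additive}
The following estimates hold uniformly in $n,j,k$.
\begin{itemize}
\item[(a)] $\log|\Phi_{0,n}v|-X_{0,n}=\cO(N(v)^r)$ for $v\in V$ with $|v|=1$.
\item[(b)] $X_{0,k}-X_{0,j}-X_{j,k}=\cO(1)$.
\item[(c)] $(\log|\Phi_{0,n}v|-X_{0,n})_+=\cO(1)$ for $v\in H$ with $|v|=1$.
\item[(d)] There are continuous functions $\lambda=\lambda(\alpha)\in\R$ and $\Sigma=\Sigma(\alpha)\ge|\sigma|$ such that
\[
\E X_{0,n}=\lambda n+O(1),\qquad\Var X_{0,n}=\Sigma^2n+O(\sqrt n),\qquad X_{0,n}-\lambda n=\cO(\sqrt n).
\]
\end{itemize}
\end{proposition}

\begin{proof}
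(a) Identity~\eqref{twoways} holds with $\psi=\Psi_{1,n+1}e$. By Corollary~\ref{weights}(a) we have $N(\Phi_{0,n}v)=\cO(N(v))$ and $N(\psi)=\cO(1)$. Condition on $\Phi_{0,n}v$ in the first bracket, and on $\psi$ in the second. Proposition~\ref{smallball} and~\eqref{I2} show that the logarithms of the absolute values of both brackets are $\cO(N(v)^r)$. Hence $\log|\Phi_{0,n}v|=\log|\psi|+\cO(N(v)^r)$. Now subtract the same relation for $v=e$.

(b) Apply (a) on $[j,k]$, conditionally on $\cF_j$, to the direction of $\Phi_{0,j}e$. Its frequency is $\cO(1)$.

(c) For $y\in V_*$, the vector $y'=y+2\|y\|e$ satisfies $\|y\|\le|y'|\le3\|y\|$ and $N(y')\le C$. Since $y=y'-2\|y\|e$, part (a) gives $\log|\Phi_{1,n}y|\le\log\|y\|+X_{1,n}+\cO(1)$ for $n\ge1$. Take $y=\Phi_{0,1}v$ and use~\eqref{energy}, part (b) and $X_{0,1}=\cO(1)$.

(d) By (b), $\E X_{0,n}+C$ is subadditive and $\E X_{0,n}-C$ is superadditive. This gives the first estimate.

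Next, split $[0,kn]$ into $k$ intervals of length $n$ by repeatedly cutting each piece at a multiple of $n$ closest to its midpoint. By (b), every cut produces an error $\cO(1)$ which depends only on the noise in the piece being cut. In generation $g\le\log_2k$ there are at most $2^g$ errors, and they are independent. By the Marcinkiewicz-Zygmund inequality their centered sum is $\cO(2^{g/2})$. Writing $\bar X=X-\E X$, we obtain
\[
\bar X_{0,kn}-\sum_{i<k}\bar X_{in,(i+1)n}=\cO(\sqrt k).
\]
For $n=1$ this gives the third estimate. For $s_n=(n^{-1}\Var X_{0,n})^{1/2}$ it gives $|s_{kn}-s_n|\le Cn^{-1/2}$. Exchanging $k$ and $n$, we see that $s_n$ converges to some $\Sigma$, with $|s_n-\Sigma|\le Cn^{-1/2}$.

The vector $\Phi_{0,n}e$ is continuous in $\alpha$ in mean square, and $X_{0,n}$ is bounded in $L^4$ for fixed $n$. So $\lambda$ and $\Sigma$ are uniform limits of continuous functions. Finally, since $B_0=\sigma\,\mathrm{Id}$, the variable $X_{0,n}-\sigma W^0_n$ is independent of $W^0$. Hence $\Sigma\ge|\sigma|$.
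\end{proof}

By the Borel-Cantelli lemma, $n^{-1}\log|\Phi_{0,n}v|\to\lambda$ almost surely for each $v\in V_*$, and no $v\in H$ grows faster. Thus $\lambda$ is the \emph{top Lyapunov exponent}. We now show that small solutions of~\eqref{spde} follow the process $X$ for a long time.

\begin{proposition}\label{shadow}
Let $u_0\in\Gamma$ and $\rho=\rho(u_0)\ge1$. If $n\le2\rho^{3/2}$ and $\lambda n\le\rho/4$, then
\[
\rho(u_n)-\rho=-X_{0,n}+\cO(1).
\]
\end{proposition}

\begin{proof}
By~\eqref{osc} and Corollary~\ref{weights}(b), $\rho(u_n)-\rho=\cO(n)$. Also $X_{0,n}=\cO(n)$. So we may assume that $\rho$ is large, and we may discard any event whose probability is $O(\rho^{-p})$ for all $p$. Put $v_k=\Phi_{0,k}u_0$ and $y_j=u_j-\Phi_{j-1,j}u_{j-1}$. Then
\begin{equation}\label{duhamel}
u_k=v_k+\sum_{j=1}^k\Phi_{j,k}y_j .
\end{equation}
By Proposition~\ref{additive}, Corollary~\ref{weights}(b) and~\eqref{linerr}, the positive part of each of the variables
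\begin{gather*}
\big|\log|v_k|+\rho-X_{0,k}\big|,\qquad|X_{0,k}-X_{0,j}-X_{j,k}|,\qquad|X_{0,j}-X_{0,j-1}|,\qquad\log N(u_j),\\
\mathbf 1_{\{y_j\ne0\}}\Big(\log\frac{|\Phi_{j,k}y_j|}{|y_j|}-X_{j,k}\Big),\qquad\mathbf 1_{\{\|u_{j-1}\|\le1\}}\log\frac{|y_j|}{\|u_{j-1}\|^{1+\gamma}}
\end{gather*}
is $\cO(1)$. For $j\le k\le n$ there are $O(\rho^3)$ such variables. Moreover $X_{0,k}\le\rho/4+\cO(\rho^{3/4})$. So we may assume that all these variables are at most $\delta\rho$, where $\delta=\gamma/30$, and that $a_k:=e^{X_{0,k}-\rho}\le e^{-2\rho/3}$ for $k\le n$.

We prove by induction that $|u_k-v_k|\le\frac12|v_k|$. Suppose this holds for all indices below $k$, and let $1\le j\le k$. Then $\|u_{j-1}\|\le e^{3\delta\rho}a_j\le1$. Consequently $|y_j|\le e^{7\delta\rho-2\gamma\rho/3}a_j$, and
\[
|\Phi_{j,k}y_j|\le e^{9\delta\rho-2\gamma\rho/3}a_k\le e^{-\gamma\rho/3}|v_k| .
\]
Since $ne^{-\gamma\rho/3}\le\frac12$, identity~\eqref{duhamel} completes the induction. Thus $\log|u_n|$ and $\log|v_n|$ differ by at most $\log2$, and the claim follows from Proposition~\ref{additive}(a).
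\end{proof}

\section{An Embedded Markov Chain}\label{sec:chain}

We observe the solution in $\Gamma$, at times whose spacing grows with the depth. Given $\kappa\in[0,1]$ and $\rho_*\ge1$, put
\[
\ell(u)=\min\{\max\{\rho(u),1\},1/\kappa\},\qquad
n(u)=\begin{cases}\lceil\ell(u)^{3/2}\rceil&\text{if }\rho(u)\ge\rho_*,\\1&\text{if }\rho(u)<\rho_*.\end{cases}
\]
We only use parameters such that $\lambda n(u)\le\rho(u)/4$ whenever $\rho(u)\ge\rho_*$.

For $u_0\in\Gamma$, let $\tau$ be the first integer $j\ge n(u_0)$ with $u_j\in\Gamma$. Put $\Delta=\rho(u_\tau)-\rho(u_0)$ and $Pf(u_0)=\E f(u_\tau)$. We abbreviate $\rho(u_0),\ell(u_0),n(u_0)$ to $\rho,\ell,n$. For general $u_0\in V_*$, let $T_0$ be the first integer time in $\Gamma$, and define $T_1<T_2<\dots$ by iterating $\tau$. Then $(u_{T_i})$ is a Markov chain on $\Gamma$ with kernel $P$. We write $\rho_i,\ell_i,n_i$ for the values of $\rho,\ell,n$ along it.

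\begin{lemma}\label{block}
For $u_0\in\Gamma$, with constants independent of $\kappa$ and $\rho_*$,
\begin{gather*}
\E\Delta=-\lambda n+O(1),\qquad\Var\Delta=\Sigma^2n+O(\sqrt n),\qquad\Delta+\lambda n=\cO(\sqrt n),\\
\tau=n+\cO(1),\qquad\sup_{t\le\tau}|\rho(u_t)-\rho+\lambda t|=\cO(n^{3/5}).
\end{gather*}
\end{lemma}

\begin{proof}
For integers $k\le n$ we have $\rho(u_k)-\rho=-X_{0,k}+\cO(1)$. This is Proposition~\ref{shadow} if $\rho\ge\rho_*$, and it follows from~\eqref{osc} otherwise. Since $w(u_k)=\cO(1)$, the oscillation of $\rho(u_t)$ on each unit interval is $\cO(1)$. By Corollary~\ref{weights}(c), so are $\tau-n$ and the oscillation on $[n,\tau]$. Now apply Proposition~\ref{additive}(d).
\end{proof}

\begin{lemma}\label{deep}
Let $\chi(u)$ be the expected number of steps in which the chain reaches $\{\rho\ge\rho_*\}$ from $u\in\Gamma$. Then $\chi$ is bounded by a constant depending only on $\rho_*$.
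\end{lemma}

\begin{proof}
Until it reaches $\{\rho\ge\rho_*\}$, the chain records every integer time in $\Gamma$. It therefore suffices to show that, from any $u_0\in\Gamma$, the solution visits $\Gamma\cap\{\rho\ge\rho_*\}$ at a bounded integer time with probability bounded below.

Let $\delta\le\frac12$. By (\textbf{R}) and Corollary~\ref{weights}(b) there are $t_0,c,w_1$, depending on $\delta$, such that $|u_{t_0}|\le\delta$ and $w(u_{t_0})\le w_1$ with probability at least $c$. We condition on $\cF_{t_0}$ on this event. By~\eqref{growth} and~\eqref{spec} there is a constant $N_1\ge w_0$ such that $|u_t|^2$ is a supermartingale as long as $N(u_t)\ge N_1$. Let $t_1$ be the first time $t\ge t_0$ with $N(u_t)\le N_1$. It is no later than the next integer time in $\Gamma$. Hence, with probability at least $\frac12$, we have $|u_{t_1}|\le2\delta$ and $t_1\le C(\delta)$.

In this case $w(u_{t_1})$ is bounded independently of $\delta$. By Corollary~\ref{weights}(c) there is $C_2$, independent of $\delta$, such that with probability at least $\frac12$ the next integer visit to $\Gamma$ occurs within time $C_2$ and at depth at least $-\log(2\delta)-C_2$. Choose $\delta$ so that this exceeds $\rho_*$.
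\end{proof}

The next lemma turns inequalities for the chain into estimates in continuous time.

\begin{lemma}\label{average}
Let $\kappa>0$. Let $f:\Gamma\to\R$ be bounded below and $\varphi:V_*\to\R$ be bounded above, both measurable and of polynomial growth in $|\rho(u)|+|u|$. Suppose that
\[
Pf(u_0)-f(u_0)\le\E\int_0^\tau\varphi(u_t)\dd t\qquad\text{for all }u_0\in\Gamma .
\]
Then $\liminf_{t\to\infty}t^{-1}\int_0^t\E\varphi(u_s)\dd s\ge0$ for every $u_0\in V_*$, and $\int\varphi\dd\mu\ge0$ for every nontrivial stationary measure $\mu$.
\end{lemma}

\begin{proof}
The index $k=\min\{i:T_i\ge t\}$ is a stopping time bounded by $t+1$. Summing the hypothesis over $i<k$ gives
\[
\inf f-\E f(u_{T_0})\le\E\int_{T_0}^{T_k}\varphi(u_s)\dd s\le\int_0^t\E\varphi(u_s)\dd s+\E\int_0^{T_0}|\varphi(u_s)|\dd s+(\sup\varphi)_+\,\E(T_k-t).
\]
The terms involving $T_0$ are finite by Corollary~\ref{weights}. Since $n$ is bounded, the increments $T_{i+1}-T_i$ have bounded second moments, so $\E(T_k-t)=O(\sqrt t)$. This proves the first claim. The claim then also holds for the bounded function $\max\{\varphi,-R\}$. Integrate it against $\mu$, use Fatou's lemma and let $R\to\infty$.
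\end{proof}

Near the threshold we need two test functions. A function of one real variable is regarded as a function on $\Gamma$ by composition with $\rho$. Let $f_1$ be smooth with bounded derivatives, and $f_1(\rho)=\rho+\rho^{3/4}$ for $\rho\ge2$.

\begin{lemma}\label{test}
There are $\rho_*$ and $\kappa_0>0$ such that the following holds whenever $|\lambda|\le\kappa\le\kappa_0$.
\begin{itemize}
\item[(a)] On $\Gamma\cap\{\rho\ge\rho_*\}$,
\begin{equation}\label{mom}
\E\Delta=n\big(-\lambda+O(\ell^{-3/2})\big),\qquad\E\Delta^2=n\big(\Sigma^2+O(\ell^{-1/2})\big),\qquad\Delta=\cO(\ell^{3/4}).
\end{equation}
\item[(b)] If $\lambda\ge0$, then $Pf_1-f_1\le n(-\lambda-c\rho^{-5/4}+C\kappa^{3/2})$ on $\Gamma\cap\{\rho\ge\rho_*\}$.
\item[(c)] If $\kappa>0$, there is a function $h$ with $|h|\le C/\kappa$ and $Ph-h\ge n(c\ell^{-5/4}-C\kappa)$ on all of $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
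Take $\rho_*\ge64$ and $\kappa_0\le1/\rho_*$. For $\rho\ge\rho_*$ we then have $\rho_*\le\ell\le\rho$ and $|\lambda|n\le2\ell^{1/2}\le\rho/4$. So the parameters are admissible, and Lemma~\ref{block} gives (a) with constants independent of $\rho_*$.

Let $f$ have bounded first and third derivatives. Expand $f(\rho+\Delta)$ to second order, and note that $\E[|\Delta|^3;|\Delta|>\rho/2]=O(\rho^{-2})$. For $\rho\ge\rho_*$ we find
\begin{equation}\label{taylor}
\frac{Pf-f}{n}=-\lambda f'(\rho)+\frac{\Sigma^2}2f''(\rho)+O\Big(\ell^{-3/2}+\ell^{-1/2}|f''(\rho)|+\ell^{3/4}\sup_{y\ge\rho/2}|f'''(y)|\Big).
\end{equation}
We have $f_1'\ge1$, $f_1''=-\frac3{16}\rho^{-5/4}$ and $\ell^{-3/2}\le\rho^{-3/2}+\kappa^{3/2}$. The error in~\eqref{taylor} is therefore $O(\rho_*^{-1/4}\rho^{-5/4}+\kappa^{3/2})$. This proves (b) for large $\rho_*$.

For (c), let $f_2$ be smooth and nondecreasing, with its first three derivatives bounded uniformly in $\kappa$, and with
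\[
f_2(\rho_*)=0,\qquad f_2'(\rho)=(1-\rho^{-1/4})e^{-\kappa\rho}\quad\text{for }\rho\ge2 .
\]
Then $f_2\le1/\kappa$. For $\rho\ge2$ we have $f_2''=\frac14\rho^{-5/4}+O(\kappa)$ and $f_2'''=O(\rho^{-9/4}+\kappa\rho^{-5/4}+\kappa^2)$. For large $\rho_*$, formula~\eqref{taylor} gives
\[
Pf_2-f_2\ge n(c\rho^{-5/4}-C\kappa)\qquad\text{on }\{\rho\ge\rho_*\}.
\]
We now fix $\rho_*$. The positive part $(f_2)_+$ satisfies the same inequality on $\{\rho\ge\rho_*\}$. On $\{\rho<\rho_*\}$ it vanishes, so that $P(f_2)_+\ge(f_2)_+$ there.

The function $\chi$ of Lemma~\ref{deep} satisfies $P\chi-\chi=-1$ on $\{\rho<\rho_*\}$. On $\{\rho\ge\rho_*\}$ it satisfies $P\chi-\chi\le C\,\PP(\rho+\Delta<\rho_*)\le C\rho^{-5/4}$, and there $\ell^{-5/4}\le\rho^{-5/4}+\kappa$. Hence $h=(f_2)_+-\delta\chi$ has the required properties for a small constant $\delta>0$.
\end{proof}

\section{The Bifurcation Theorem}\label{sec:main}

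We begin with the normal form. For $Z_0\le0$, the Brownian motion on $(-\infty,0]$ with drift $a$, variance $\Sigma^2$ and reflection at $0$ is
\[
Z_t=Y_t-\max\Big\{0,\sup_{s\le t}Y_s\Big\},\qquad Y_t=Z_0+at+\Sigma\,b_t,
\]
where $b$ is a standard Brownian motion independent of $Z_0$.

\begin{theorem}[Normal form]\label{thm:nf}
Let Assumptions~\ref{ass} hold. Let $\varepsilon\to0$ along a sequence, and suppose that $\alpha_\varepsilon\to\alpha_*$ and $\lambda(\alpha_\varepsilon)/\varepsilon\to a\in\R$. Let $u^\varepsilon$ solve~\eqref{spde} with parameter $\alpha_\varepsilon$ and with an initial value in $V_*$ that is independent of $W$. Suppose that $N(u_0^\varepsilon)+\|u_0^\varepsilon\|$ is tight and that $\varepsilon\log|u_0^\varepsilon|$ converges in law to $Z_0$. Then
\[
\big(\varepsilon\log|u^\varepsilon_{t/\varepsilon^2}|\big)_{t\ge0}\ \Longrightarrow\ (Z_t)_{t\ge0}\qquad\text{in }C([0,\infty)),
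\]
where $Z$ is the reflected Brownian motion with drift $a$ and variance $\Sigma(\alpha_*)^2$.
\end{theorem}

\begin{proof}
By Corollary~\ref{weights}(c), the time $T_0$ and the oscillation of $\rho$ before $T_0$ are tight. So we may assume $u^\varepsilon_0\in\Gamma$. We use the chain of Lemma~\ref{test} with $\kappa=(|a|+1)\varepsilon$. Since $\rho_*$ is fixed, \eqref{mom} holds on all of $\Gamma$ after enlarging the constants.

Put $t_i=\varepsilon^2\sum_{j<i}n_j$ and define $i(t)$ by $t_{i(t)}\le t<t_{i(t)+1}$. This is a stopping time for the chain, because $t_{i+1}$ is known at step $i$. The mesh is $\varepsilon^2n_j=O(\varepsilon^{1/2})$. Fix a time horizon $T$. All sums below run over $j\le i(T)$, and constants may depend on $T$.

\emph{Step 1: little time is spent at small depth.} Summing Lemma~\ref{test}(c) along the chain and using $\sum n_j\le C\varepsilon^{-2}$ gives $\E\sum n_j\ell_j^{-5/4}\le C/\varepsilon$. Each term of this sum is bounded below by a positive constant. Together with H\"older's inequality we get
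\begin{equation}\label{occ}
\E\,i(T)\le C/\varepsilon,\qquad\varepsilon^2\,\E\sum n_j\ell_j^{-1/2}\le C\varepsilon^2(\varepsilon^{-2})^{3/5}(\varepsilon^{-1})^{2/5}=C\varepsilon^{2/5}.
\end{equation}

\emph{Step 2: convergence of the square.} Put $Q^\varepsilon_t=(\varepsilon\rho_{i(t)})^2$. One step changes $Q=(\varepsilon\rho)^2$ by $\xi=\varepsilon^2(2\rho\Delta+\Delta^2)$. As long as $Q$ stays below a fixed level, we have $|\rho|\le C\ell\le C/\varepsilon$ and $\varepsilon\rho=\sqrt Q+O(\varepsilon)$. So~\eqref{mom} and Lemma~\ref{block} give
\begin{align*}
\E\xi&=\varepsilon^2n\big(\Sigma^2-2a\sqrt Q+o(1)+O(\ell^{-1/2})\big),\\
\Var\xi&=\varepsilon^2n\big(4\Sigma^2Q+O(\varepsilon^{1/4})\big),\qquad\xi=\cO(\varepsilon^{1/4}).
\end{align*}
By~\eqref{occ} the accumulated errors tend to zero in probability. There are $O(\varepsilon^{-2})$ steps, so the largest jump tends to zero in $L^2$.

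We apply the diffusion approximation theorem~\cite[Chapter~7, Theorem~4.1]{EK}. It gives convergence in law to a well-posed diffusion with continuous coefficients under the following conditions, up to any fixed time and the exit from any bounded set. The initial laws converge. The predictable drift and quadratic variation are uniformly close in probability to the time integrals of the coefficients along the process. The largest jumps of these two processes and of $Q^\varepsilon$ tend to zero in $L^2$. We have verified these conditions for
\[
\mathrm{d}Q=\big(\Sigma^2-2a\sqrt{Q_+}\big)\dd t+2\Sigma\sqrt{Q_+}\dd b,\qquad\Sigma=\Sigma(\alpha_*).
\]
This equation is well posed. Indeed, it is a squared Bessel equation driven by $b_t-at/\Sigma$, so Girsanov's theorem and the Yamada-Watanabe theorem apply. By It\^o's formula $Z^2$ is a weak solution. Hence $-\varepsilon\rho_{i(\cdot)}\Rightarrow Z$.

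\emph{Step 3: return to the original time.} By Lemma~\ref{block} and~\eqref{occ},
\[
\E\max_{i\le i(T)+1}|\varepsilon^2T_i-t_i|\le C\varepsilon^2\,\E(i(T)+1)\le C\varepsilon .
\]
By Lemma~\ref{block}, the oscillation of $\varepsilon\rho(u_t)$ on each interval $[T_i,T_{i+1}]$ is $\cO(\varepsilon^{1/10})$. Its maximum over $O(\varepsilon^{-2})$ intervals tends to zero in probability. Since $Z$ is continuous, the theorem follows.
\end{proof}

\begin{theorem}[Bifurcation]\label{thm:tri}
Let Assumptions~\ref{ass} hold. Then~\eqref{spde} has a nontrivial stationary measure if and only if $\lambda>0$. More precisely, the following holds for every $u_0\in V_*$.
\begin{itemize}
\item[(a)] If $\lambda<0$, then $t^{-1}\log|u_t|\to\lambda$ almost surely.
\item[(b)] If $\lambda=0$, then $t^{-1/2}\log|u_t|$ converges in law to $-\Sigma|b_1|$. In particular $u_t\to0$ in probability. Nevertheless $\limsup_{t\to\infty}|u_t|>0$ almost surely.
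\item[(c)] If $\lambda>0$, then for every $p\ge1$ there is $C(\alpha,p)$, independent of $u_0$, such that
\[
\limsup_{t\to\infty}\frac1t\int_0^t\E\big|\log|u_s|\big|^p\dd s\le C(\alpha,p).
\]
\end{itemize}
\end{theorem}

\begin{proof}
(b) The limit law is Theorem~\ref{thm:nf} with $a=0$ and $Z_0=0$. Lemma~\ref{test}(b) with $\kappa=0$ gives $Pf_1-f_1\le-c$ on $\{\rho\ge\rho_*\}$. Since $f_1$ is bounded below on $\Gamma$, the chain returns to $\{\rho<\rho_*\}$ infinitely often.

For $\lambda\ne0$ we choose different parameters. Let $\kappa>0$, $\bar n=\lceil\kappa^{-3/2}\rceil$ and $\rho_*=\max\{1/\kappa,4|\lambda|\bar n\}$, so that $n=\bar n$ on $\{\rho\ge\rho_*\}$. If $\kappa$ is small, Lemma~\ref{block} shows that on this set $\E\Delta\ge1$ for $\lambda<0$, and $\E\Delta\le-1$ for $\lambda>0$. All moments of $\Delta$ are bounded on $\Gamma$, with bounds depending on $\kappa$.

(a) By the H\'ajek-R\'enyi inequality for martingales there is $R$ with the following property. If $\rho_0\ge\rho_*+R$, then with probability at least $\frac12$ we have $\rho_i\ge\rho_*+i/2$ for all $i$. From any state the chain reaches $\{\rho\ge\rho_*\}$, by Lemma~\ref{deep}. There $\PP(\Delta\ge\frac12)$ is bounded below, so the chain reaches $\{\rho\ge\rho_*+R\}$ with probability bounded below. Thus $\PP(\rho_i\to\infty)$ is bounded below uniformly in the initial state. By L\'evy's zero-one law it equals one.

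By Lemma~\ref{block} and the strong law for martingale differences, all limit points of $\rho_i/i$ and $T_i/i$ lie within $C$ of $-\lambda\bar n$ and $\bar n$, respectively. Here $C$ does not depend on $\kappa$. By the Borel-Cantelli lemma, the length of $[T_i,T_{i+1}]$ and the oscillation of $\rho(u_t)$ on it are $o(i)$. So all limit points of $t^{-1}\log|u_t|$ lie within $C/\bar n$ of $\lambda$. Now let $\kappa\to0$.

(c) Here constants depend on $\alpha$ and on the integer $p\ge1$. The function $f=\rho^{2p}$ satisfies $Pf-f\le C-\rho_+^{2p-1}$ on $\Gamma$. By Lemma~\ref{block},
\[
\E\int_0^\tau\rho(u_t)_+^{2p-1}\dd t\le C(1+\rho_+^{2p-1}).
\]
Hence Lemma~\ref{average} applies with $\varphi=C'-c\rho_+^{2p-1}$. The negative part of $\rho$ is controlled by~\eqref{diss}. This proves (c).

If $\lambda\le0$, all solutions tend to zero in probability, so there is no nontrivial stationary measure. Let $\lambda>0$. The sets $\{\|u\|\le R,\ |u|\ge1/R\}$ are compact in $H$. By (c) and~\eqref{diss}, the time averages of the laws of $u_t$ are uniformly concentrated on these sets as $R\to\infty$. By (\textbf{D}), the transition probabilities are weakly continuous on each of them. The Krylov-Bogoliubov argument yields a stationary measure carried by their union $V_*$.
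\end{proof}

\begin{theorem}[Scaling of the bifurcating measures]\label{thm:scal}
Let Assumptions~\ref{ass} hold. There is $\lambda_0>0$ such that, for $0<\lambda(\alpha)\le\lambda_0$, every nontrivial stationary measure $\mu_\alpha$ satisfies
\begin{equation}\label{linear}
c_p\,\lambda(\alpha)\le\int|u|^p\dd\mu_\alpha\le C_p\,\lambda(\alpha)\qquad\text{for all }p>0 .
\end{equation}
If $\alpha\to\alpha_*$ with $\lambda(\alpha)>0=\lambda(\alpha_*)$, then for any choice of the measures $\mu_\alpha$,
\begin{equation}\label{explaw}
\mu_\alpha\big(|u|\le e^{-x/\lambda(\alpha)}\big)\longrightarrow\exp\big(-2x/\Sigma(\alpha_*)^2\big)\qquad\text{for all }x\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
We use the chain of Lemma~\ref{test} with $\kappa=\lambda$, and apply Lemma~\ref{average} three times.

For the upper bound we claim that $\E\int_0^\tau|u_t|^p\dd t\le C_pn\ell^{-5/4}$ on $\Gamma$. The integral is $\cO(n)$ by~\eqref{diss} and $\tau=n+\cO(1)$. This suffices if $\rho<\rho_*$. If $\rho\ge\rho_*$, Lemma~\ref{block} gives $\sup_{t\le\tau}|\rho(u_t)-\rho|=\cO(\rho^{9/10})$. So the integral is at most $\tau e^{-p\rho/2}$ outside an event of probability $O(\rho^{-3})$, and the claim follows from the Cauchy-Schwarz inequality. By Lemma~\ref{test}(c) we may therefore take $f=-h$ and $\varphi=C\lambda-c_p|u|^p$. This gives the upper bound in~\eqref{linear}.

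For the lower bound, let $\lambda_0$ be so small that Lemma~\ref{test}(b) gives $Pf_1-f_1\le-\lambda n/2$ on $\{\rho\ge\rho_*\}$. On $\{\rho<\rho_*\}$ we have $Pf_1-f_1\le C$, and $\E\int_0^\tau\min\{|u_t|^p,1\}\dd t\ge c_p$ by~\eqref{osc}. Since $\E\tau\le Cn$, we may take $f=f_1$ and $\varphi=C_p\min\{|u|^p,1\}-c\lambda$. This gives the lower bound.

Finally let $f=\rho^2$. By~\eqref{mom} and $\ell^{-3/2}\le\rho^{-3/2}+\lambda^{3/2}$ on $\{\rho\ge\rho_*\}$, we have $Pf-f\le n(C-\lambda\rho_+)$ on $\Gamma$ if $\lambda_0$ is small. Moreover $\E\int_0^\tau\rho(u_t)_+\dd t\le Cn(1+\rho_+)$. Taking $\varphi=C'-c\lambda\rho_+$ gives $\int\lambda\rho_+\dd\mu_\alpha\le C$. Together with Corollary~\ref{weights}(b), this shows that $\lambda\log|u|$ and $w(u)$ are tight under $\mu_\alpha$.

Apply Theorem~\ref{thm:nf} to the stationary solutions, with $\varepsilon=\lambda(\alpha)$ and $a=1$. It shows that every limit law of $\lambda\log|u|$ is invariant for $Z$. The only invariant law of $Z$ has density proportional to $e^{2z/\Sigma^2}$ on $(-\infty,0]$. This proves~\eqref{explaw}.
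\end{proof}

\begin{remark}\
\begin{itemize}
\item[1)] We have $\int|u|^2\dd\mu_\alpha\le\delta\int|u|\dd\mu_\alpha+\big(\mu_\alpha(|u|\ge\delta)\int|u|^4\dd\mu_\alpha\big)^{1/2}$. By~\eqref{linear}, it follows that $\mu_\alpha(|u|\ge\delta)\asymp\lambda$ for a fixed small $\delta>0$. The bifurcating measures converge weakly to $\delta_0$, but their supports do not shrink to the steady state.
\item[2)] The proofs of Theorem~\ref{thm:tri}(c) and of the existence of a nontrivial stationary measure use neither (\textbf{R}) nor the condition $B_0=\sigma\,\mathrm{Id}$.
\end{itemize}
\end{remark}

\section{Examples}\label{sec:ex}

Let $d\le3$ and $\mathbb T^d=(\R/2\pi\mathbb Z)^d$. From now on $n$ denotes the number of components and $\Delta$ the Laplacian. For $u:\mathbb T^d\to\R^n$ and $\sigma>0$ consider
\begin{equation}\label{example}
\mathrm{d}u=(-\cP u+f_\alpha(u))\dd t+\sigma g(u)\Big(\mathrm{d}W^0+\sum_{j=1}^d\big(\cos x_j\dd W^j+\sin x_j\dd W^{d+j}\big)\Big).
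\end{equation}
We assume that $f_\alpha,g\in C^2(\R^n;\R^n)$ vanish at $0$, that $J=f_\alpha'(0)$ is continuous in $\alpha$, and that $g'(0)=\mathrm{Id}$. For $y,\eta\in\R^n$ we require
\begin{gather*}
|f_\alpha''(y)|\le C(1+|y|),\qquad\eta\cdot f_\alpha'(y)\eta\le C|\eta|^2,\qquad y\cdot f_\alpha(y)\le C|y|^2-c|y|^4,\\
|g'(y)|+|g''(y)|\le C,\qquad y\cdot g(y)\ge c|y|^2 .
\end{gather*}

\begin{theorem}\label{thm:ex}
Equation~\eqref{example} satisfies Assumptions~\ref{ass}, with $H=L^2$ and $V=H^1$, in each of the following cases.
\begin{itemize}
\item[(a)] $n=1$ and $\cP=(1+\Delta)^2$.
\item[(b)] $\cP=-D\Delta$, where $D$ is diagonal with distinct positive entries, and for each $\alpha$ the directed graph with edges $\{(i,j):i\ne j,\ J_{ij}\ne0\}$ is strongly connected.
\end{itemize}
\end{theorem}

\begin{proof}
Take $A=1+\cP$ and $F(u)=u+f_\alpha(u)$. Put $\theta=\frac12$ in case (a) and $\theta=1$ in case (b). Then $\cP$ has order $2/\theta$ and $\|\cdot\|$ is equivalent to the $H^1$-norm. The bounds~\eqref{growth} are immediate.

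\emph{Step 1: assumptions} (\textbf{D}), (\textbf{L}) \emph{and} (\textbf{R}). For $Y=|u|^2+|\nabla u|^2$, It\^o's formula and the bounds on $f_\alpha$ and $g$ give
\[
\mathrm{d}Y\le\big(-c|A^{(1+\theta)/2}u|^2-c|u|^4+CY\big)\dd t+\mathrm{d}M,\qquad\mathrm{d}\langle M\rangle\le CY^2\dd t .
\]
The same holds for Fourier-Galerkin approximations. The drift is one-sided Lipschitz in $L^2$ and the noise is Lipschitz in $L^2$. The monotonicity method~\cite{KR} therefore gives a unique solution with the properties listed in (\textbf{D}), and $\E|u_t-u'_t|^2\le e^{Ct}|u_0-u_0'|^2$.

By interpolation, $Y^{4/3}\le C(|u|^4+\|u\|_{H^2}^2)$. So the drift of $Y$ is at most $CY-cY^{4/3}$, which gives the first bound in~\eqref{diss}. We also obtain
\begin{equation}\label{Ybound}
\sup_{t\le1}Y_t+\int_0^1\|u_t\|_{H^2}^2\dd t=\cO(Y_0).
\end{equation}
By Agmon's inequality, $|F(u)|^2/|u|^2\le C(1+\|u\|_{L^\infty}^4)\le C(1+Y\|u\|_{H^2}^2)$. This gives the second bound in~\eqref{diss}.

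Since $H^1\subset L^6$, we have $|f_\alpha(u)-Ju|+|g(u)-u|\le C(\|u\|^2+\|u\|^3)$. The $L^2$-estimate for $u_t-\Phi_{0,t}u_0$ and~\eqref{Ybound} give~\eqref{linerr} with $\gamma=1$.

Under the measure for which $W^0_t+at$ is a Brownian motion on $[0,1]$, we have $\E|u_1|^2\le e^{C-2c\sigma a}|u_0|^2$. For large $a$, the event $\{|u_1|\le\delta\}$ has probability at least $\frac12$ under this measure. By the Cauchy-Schwarz inequality, its original probability is at least $\frac14e^{-a^2}$. This proves (\textbf{R}).

\emph{Step 2: estimate~\eqref{I1}.} We extend all operators complex-linearly. Let $b_1,\dots,b_\nu$ be multiplication operators chosen from $e^{\pm\mathrm{i}x_1},\dots,e^{\pm\mathrm{i}x_d}$. Each is a linear combination of two of the $B_k$. By~\eqref{chaos} and the Cauchy-Schwarz inequality, for any bounded linear $T$,
\begin{equation}\label{word}
\E|T\Phi_{0,1}v|^2\ge C^{-\nu}\int_{0<t_1<\dots<t_\nu<1}\big|TS_{1-t_\nu}b_\nu S_{t_\nu-t_{\nu-1}}\cdots b_1S_{t_1}v\big|^2\dd t .
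\end{equation}
Here $S_t=e^{t\cL}$ with $\cL=-\cP+J$. It acts on the Fourier mode $k$ by a matrix of norm at most $e^{t(C-c|k|^2)}$, whose inverse has norm at most $\exp(Ct(1+|k|)^{2/\theta})$.

Let $|v|=1$ and $R=CN(v)^{1/2}$ with $C$ large. At least half of the mass of $v$ lies on modes $|k|\le R$, so one of them satisfies $|\hat v(k)|\ge cR^{-d/2}$. Choose $\nu\le dR$ factors $b_l$ that move this $k$ to $0$ along a shortest lattice path. For $t_\nu\le R^{-2/\theta}$ and $T=\mathrm{Id}$, the zeroth Fourier coefficient of the vector in~\eqref{word} has norm at least $c|\hat v(k)|$. Hence
\[
\E|\Phi_{0,1}v|^2\ge c\,C^{-\nu}R^{-d}R^{-2\nu/\theta}/\nu!\ge e^{-CR\log R}.
\]
The adjoint equation has the same form. So~\eqref{I1} holds with $\beta=2/3$.

\emph{Step 3: a large Fourier coefficient.} Let $|v|=|\psi|=1$ and $\Lambda=(N(v)+N(\psi))^{1/\theta}$. The functions $\tilde v=S_{1/2}v$ and $\tilde\psi=S^*_{1/2}\psi$ are entire in $x$, and bounded by a constant on each complex strip. By Step~2, their $L^2$-norms are at least $e^{-C\Lambda}$. Choose components $\tilde v_j$ and $\tilde\psi_i$ whose supremum norms are at least $e^{-C\Lambda}$.

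Apply Lemma~\ref{cartan} on the segments from a maximum point of $|\tilde v_j|$ to the boundary of the period cube centered there. For large $C'$ it shows that $|\tilde v_j|\ge e^{-C'\Lambda}$ on at least two thirds of the torus. The same holds for $\tilde\psi_i$. So the product $\tilde\psi_i\tilde v_j$ has $L^2$-norm at least $e^{-C\Lambda}$. Its Fourier coefficients are $O(e^{-|k|})$. Consequently there is $k$ with $|k|\le C\Lambda$ and
\begin{equation}\label{coef}
\big|\langle\tilde\psi,e^{\mathrm{i}k\cdot x}E_{ij}\tilde v\rangle\big|\ge e^{-C\Lambda},
\end{equation}
where $E_{ij}$ denotes a matrix unit.

\emph{Step 4: commutators.} Let $\partial X=X\cL-\cL X$, and let $\mathfrak A$ be the linear span of all products $(\partial^{a_\nu}b_\nu)\cdots(\partial^{a_1}b_1)$. This is an algebra that contains the identity and is closed under $\partial$. We claim that it contains all $E_{ij}$. For $n=1$ there is nothing to prove. In case (b),
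\[
[[\cL,e^{\mathrm{i}x_1}],e^{-\mathrm{i}x_1}]=2D .
\]
Since the entries of $D$ are distinct, each $E_{ii}$ is a polynomial in $D$ and lies in $\mathfrak A$. For $i\ne j$ we have $E_{ii}\,\partial E_{jj}=-J_{ij}E_{ij}$. Products along paths in the graph give all $E_{ij}$.

By compactness of the parameter interval, the representations of the $E_{ij}$ can be chosen with uniformly bounded length and coefficients. Write $e^{\mathrm{i}k\cdot x}$ as a product of the $e^{\pm\mathrm{i}x_l}$. By~\eqref{coef} there are then $\nu\le C\Lambda$, factors $b_l$, and a multi-index $a$ of order at most a constant $a_0$, such that
\begin{equation}\label{deriv}
\big|\langle\tilde\psi,(\partial^{a_\nu}b_\nu)\cdots(\partial^{a_1}b_1)\tilde v\rangle\big|\ge e^{-C\Lambda}.
\end{equation}

\emph{Step 5: estimate~\eqref{I2}.} For $\frac12\le t_1\le\dots\le t_\nu\le1$ put
\[
\Theta(t)=\langle\psi,S_{1-t_\nu}b_\nu S_{t_\nu-t_{\nu-1}}\cdots b_1S_{t_1}v\rangle .
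\]
Differentiation in $t_l$ replaces $b_l$ by $\partial b_l$. So the bracket in~\eqref{deriv} is a partial derivative of $\Theta$ at $(\frac12,\dots,\frac12)$. The vector $S_{t_1}v$ is bounded in every Sobolev space, and $S_t$ and $b_l$ are bounded operators on each of them. Hence all derivatives of $\Theta$ of order at most $a_0+1$ are bounded by $C^{\nu+1}\le e^{C\Lambda}$.

Pass to the variables $s_l=t_l-t_{l-1}\ge0$, where $t_0=\frac12$. The upper bounds keep their form, and some derivative of order at most $a_0$ at $s=0$ still has modulus at least $e^{-C\Lambda}$. Approximate this derivative by a forward difference quotient with step $e^{-C'\Lambda}$, where $C'$ is large. This produces a point $s^*$ with $\sum_ls_l^*\le\frac14$ and $|\Theta(s^*)|\ge e^{-C\Lambda}$. By the bound on the first derivatives, $|\Theta|\ge\frac12e^{-C\Lambda}$ on the cube $s^*+[0,e^{-C''\Lambda}]^\nu$ for large $C''$. This cube lies in the domain and has volume at least $e^{-C\Lambda^2}$. Now~\eqref{word} with $T=\langle\psi,\cdot\rangle$ gives $\E\langle\psi,\Phi_{0,1}v\rangle^2\ge e^{-C\Lambda^2}$, which is~\eqref{I2}.
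\end{proof}

\begin{example}[Swift-Hohenberg equation]
Take $\cP=(1+\Delta)^2$ and $f_\alpha(u)=\alpha u+bu^2-u^3$ with $b\in\R$. This includes~\eqref{SHintro}. The parameter only multiplies $\Phi_{0,t}$ by $e^{\alpha t}$. Hence $\lambda(\alpha)=\alpha-\alpha_c$ for a finite number $\alpha_c$ that depends only on $\sigma$ and $d$. For every $\sigma>0$, nontrivial stationary measures exist exactly for $\alpha>\alpha_c$. Near the threshold all their moments are of order $\alpha-\alpha_c$. The deterministic center space has dimension $2d$, but the limit in Theorem~\ref{thm:nf} is the same one-dimensional process for all $b$ and $g$.
\end{example}

\begin{example}[Reaction-diffusion systems]
Take $n=2$, distinct diffusivities, and $f_\alpha(y)=(J_0+\alpha)y-|y|^2y$, where the off-diagonal entries of $J_0$ are nonzero. If they have opposite signs, the system is of activator-inhibitor type and is not cooperative. Depending on $J_0$ and $D$, its first deterministic instability may be of Turing or of Hopf type. In either case $\lambda(\alpha)=\alpha-\alpha_c$, and Theorems~\ref{thm:nf}--\ref{thm:scal} apply. The case $n=1$ covers the Allen-Cahn equation with initial data of arbitrary sign.
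\end{example}

\end{document}
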